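\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Nodal domains without quantum unique ergodicity]{A square root lower bound for the number of nodal domains, with and without quantum unique ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for any compact hyperbolic triangle group, every even or odd eigenfunction with eigenvalue $\lambda^2$ has at least $c\lambda^{1/2}$ nodal domains. Neither arithmeticity nor Quantum Unique Ergodicity is assumed. On other negatively curved surfaces with a reflection, Quantum Unique Ergodicity is shown to imply $c\lambda^{1/2}$ sign changes on every segment of the fixed geodesic.
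\end{abstract}
\maketitle

\section{Introduction}
\subsection{Nodal domains of even and odd eigenfunctions}
Let $M$ be a Riemannian surface with an isometric involution $\tau\ne\mathrm{id}$, and let $u$ be a real valued function with
\[
-\Delta u=\lambda^2u,\qquad \|u\|_{L^2(M)}=1,\qquad u\circ\tau=\pm u .
\]
We call $u$ even or odd according to the sign, and write $\mathcal N(u)$ for the number of components of $\{u\neq0\}$. On a geodesic segment $\beta\subset\mathrm{Fix}(\tau)$ put $f=u|_\beta$ if $u$ is even and $f=\lambda^{-1}\partial_nu|_\beta$ if $u$ is odd. Let $S_\beta(u)$ be the number of sign changes of $f$.

If $\Gamma$ is a compact triangle group, then $\Gamma\backslash\mathbb H$ consists of two copies of a hyperbolic triangle $\Omega$, and we take $\tau$ to be the reflection exchanging them. The even and odd eigenfunctions are the Neumann and Dirichlet eigenfunctions of $\Omega$. Jang and Jung \cite{JJ} proved that $\mathcal N(u)\to\infty$, with no rate, when $\Gamma$ is one of the finitely many arithmetic triangle groups and $u$ is a Hecke--Maass eigenform. Such forms are even or odd \cite[\S6]{JJ}. Our main result removes both arithmetic hypotheses and gives a rate.

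\begin{theorem}\label{main}
Let $\Gamma$ be any compact hyperbolic triangle group. There is $c>0$ such that every even or odd eigenfunction on $\Gamma\backslash\mathbb H$ satisfies
\[
\mathcal N(u)\ge c\lambda^{1/2}.
\]
Moreover, if $\lambda$ is large, then $S_\beta(u)\ge c\lambda^{1/2}$ for some side $\beta$ of $\Omega$.
\end{theorem}

\begin{remark}
For Hecke--Maass forms, Ghosh, Reznikov and Sarnak \cite{GRS1,GRS2} obtained lower bounds of size up to $\lambda^{1/12-\epsilon}$ under the Lindel\"of hypothesis. On the modular surface, Zenz \cite{Zenz} recently proved unconditionally that even Hecke--Maass cusp forms satisfy $S_\beta(u)\gg\lambda^{1/6-\epsilon}$ on fixed vertical segments. These works, like \cite{JJ}, use arithmetic Quantum Unique Ergodicity (QUE) \cite{Lin,Sou}. QUE is not known in the generality of Theorem \ref{main}.
\end{remark}

When QUE is available we obtain the same exponent on each segment and on general surfaces. We say that QUE holds for $\{u_j\}$ if $\lambda_j\to\infty$ and the microlocal lifts of $u_j$, tested against compactly supported symbols, converge to a positive multiple of Liouville measure.

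\begin{theorem}\label{que}
Let $M$ be a complete surface without conjugate points, and let $\beta\subset\mathrm{Fix}(\tau)$ be a geodesic segment. If QUE holds for a sequence $\{u_j\}$ of even or odd eigenfunctions, then
\[
\liminf_{j\to\infty}\lambda_j^{-1/2}S_\beta(u_j)>0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $\beta$ be a compact segment of the imaginary axis above $i$. Hecke--Maass cusp forms for $\mathrm{PSL}_2(\mathbb Z)$ with $\lambda$ large satisfy $S_\beta(u)\gg_\beta\lambda^{1/2}$, and the even ones have $\gg_\beta\lambda^{1/2}$ nodal domains meeting $\beta$.
\item Let $M$ be closed, oriented and negatively curved, with $\tau$ orientation-reversing and $\mathrm{Fix}(\tau)$ separating. In any orthonormal basis of even and odd eigenfunctions, $\mathcal N(u_j)\gg\lambda_j^{1/2}$ along a subsequence of density one, and along the whole sequence if QUE holds.
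\end{enumerate}
\end{corollary}

Part (1) raises the exponent of \cite{Zenz} from $1/6-\epsilon$ to $1/2$. In the density one setting of (2), Jung and Zelditch \cite{JZ} proved that $\mathcal N(u_j)\to\infty$, and Zelditch \cite{Zel} obtained a power of $\log\lambda_j$.

\begin{remark}
The expected orders are $\lambda$ for $S_\beta(u)$ and $\lambda^2$ for $\mathcal N(u)$ (see \cite{GRS1}), and we do not reach them. We also do not remove QUE for surfaces other than triangle quotients. The second assertion of Theorem \ref{main} fails for the Euclidean equilateral triangle: in barycentric coordinates, the Dirichlet eigenfunction $\sum_i\sin(2\pi kx_i)$ has normal derivative proportional to $1-\cos(2\pi kx_2)$ on the side $x_1=0$. This triangle is exactly the case of equality in Lemma \ref{weight}.
\end{remark}

\subsection{Sketch of the proof}
As in \cite{GRS1,JZ}, it suffices to count sign changes. Suppose there are $o(\lambda^{1/2})$ of them. The points within a bounded number of wavelengths of a sign change then form a set of length $o(\lambda^{-1/2})$. In \S\ref{small} we use long time averaging, in the manner of B\'erard \cite{Ber}, to show that such a set carries no mass in the limit, apart from glancing frequencies. So $f$ behaves like a nonnegative function with spectrum in $[-\lambda,\lambda]$. For such a function, a narrow band of frequencies around $0$ has at least four times the mass of a band of the same width around any frequency beyond $\lambda/2$ (\S\ref{few}). This is incompatible with QUE.

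Playing positivity against a Rellich identity is the idea of \cite{JJ}. Counting at the scale of a wavelength, with a multiplier that vanishes at the glancing frequencies, appears in \cite{Zenz}, which builds on \cite{JY}. The factor four comes from an inequality of Fej\'er \cite{Fej}; compare \cite{BK}.

Without QUE we follow the waves of frequency near $0$. They leave one side of the triangle perpendicularly and meet another side obliquely. Positivity forces a larger mass of perpendicular waves at the point of arrival, and we repeat (\S\ref{mirror}). Each point receives only two perpendiculars from the other sides, and we show in \S\ref{geom} that the gain outweighs this overlap in every hyperbolic triangle. The total mass would then exceed itself.

\section{Restriction of eigenfunctions to small sets}\label{small}
In this section and the next, $M$ is complete without conjugate points, $\ell\subset\mathrm{Fix}(\tau)$ is a geodesic, and $\beta\subset\ell$ is a bounded open segment. We use Fermi coordinates $(x,n)$, so that $\tau(x,n)=(x,-n)$ and $\Delta=\partial_x^2+\partial_n^2$ along $\ell$. Assume $\lambda\ge1$ and put
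\[
h=\lambda^{-1},\qquad D=-ih\partial_x,\qquad g=(1-D^2)f .
\]

\begin{lemma}\label{noncon}
We have $\|D^kg\|_{L^2(\beta)}\le C_k$ for all $k\geq 0$. For every $T\ge1$ and every measurable $E\subset\beta$,
\[
\int_E|g|^2dx\le \frac CT+C_T\lambda^{1/2}|E| .
\]
\end{lemma}
\begin{proof}
Suppose $v$ vanishes on $\ell$. Multiply $(h^2\Delta+1)v$ by a cutoff times $\partial_n\bar v$ and integrate over $n>0$. This gives the Rellich estimate
\[
\|h\partial_nv\|_{L^2(\beta)}\ll\|v\|+\|h\nabla v\|+h^{-1}\|(h^2\Delta+1)v\|,
\]
with $L^2$ norms on the right over a fixed neighborhood of $\bar\beta$.

Let $Q=-h\partial_n$ in the even case and $Q=1-D^2$ in the odd case. Put $Bw=h\partial_n(Qw)|_\ell$, so that $Bu=g$. Let $w$ have the same parity as $u$, and spectrum in $[j,j+1)$ for $\sqrt{-\Delta}$. By elliptic regularity, each local semiclassical Sobolev norm of $w$ and of $h^{-1}(h^2\Delta+1)w$ is bounded by $\|w\|_{L^2(M)}$ times a power of $2+|j-\lambda|$. The commutator $[h^2\Delta,D^kQ]$ is $h$ times a semiclassical differential operator. The Rellich estimate for the odd function $v=D^kQw$ therefore gives
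\begin{equation}\label{cluster}
\|D^kBw\|_{L^2(\beta)}\le C_k(1+|j-\lambda|)^{C_k}\|w\|_{L^2(M)} .
\end{equation}
Taking $w=u$ proves the first assertion.

Fix an even Schwartz function $\rho\ge0$ with $\rho(0)=1$ and $\hat\rho$ compactly supported, and let
\[
m(s)=\rho(T(s-\lambda))+\rho(T(s+\lambda))=\frac1{\pi T}\int\hat\rho(t/T)\cos(\lambda t)\cos(st)\,dt .
\]
Let $\Pi$ be the projection onto functions with the parity of $u$. Since $m\ge0$ and $m(\lambda)\ge1$, every unit vector $\phi\in L^2(E)$ satisfies
\[
|\langle g,\phi\rangle|^2\le\langle B\,m(\sqrt{-\Delta})\Pi B^*\phi,\phi\rangle .
\]
Write $m=m_0+m_1$, where $m_0$ is obtained by inserting in the integral a fixed cutoff equal to $1$ near $t=0$. For $s\ge0$ we have $m_0(s)\ll_NT^{-1}(1+|s-\lambda|)^{-N}$, uniformly in $T$. By \eqref{cluster}, summed over $j$, the contribution of $m_0$ is $O(1/T)$.

For $m_1$ we use the following consequence of the Hadamard parametrix (\cite{Ber}, \cite[\S3.6]{Sog}). On a surface without conjugate points, if $a\in C_0^\infty(\mathbb R\setminus\{0\})$, then the derivatives of order $k\geq0$ of the kernel of $\int a(t)e^{i\lambda t}\cos(t\sqrt{-\Delta})dt$ are $O_a(\lambda^{k+1/2})$ on compact sets. Indeed, by finite propagation speed the kernel is a finite sum of kernels on the universal cover. Up to a negligible error, each has the form $\lambda^{1/2}\sum_\pm e^{\pm i\lambda\,\mathrm{dist}}a_\pm$, with $a_\pm$ bounded in $C^\infty$ and supported away from the diagonal.

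Hence the kernel of $Bm_1(\sqrt{-\Delta})\Pi B^*$ is $O_T(\lambda^{1/2})$. Its contribution is $O_T(\lambda^{1/2}\|\phi\|_{L^1}^2)=O_T(\lambda^{1/2}|E|)$.
\end{proof}

\section{Rellich type analysis when there are few sign changes}\label{few}
\subsection{The limit measure on the fixed geodesic}
Let $\{u_j\}$ have fixed parity, $\lambda_j\to\infty$, and a single semiclassical measure $\mu$. We often drop the index $j$. The measure $\mu$ is invariant under $\tau$ and the geodesic flow \cite[Ch.~5]{Zw}. Near the unit covectors $(x,0,\xi,\pm\sqrt{1-\xi^2})$ with $|\xi|<1$, it is therefore the product of the flow time and a \emph{flux measure} $\mu_\ell$ on $\ell\times(-1,1)$, which is the same for both signs.

We use the Rellich formula of \cite{CTZ}, in the form given for an arbitrary $\mu$ in \cite[\S1.2]{GZ}; its proof is local. After absorbing an absolute constant into $\mu_\ell$, it states that for $a\in C_0^\infty(\beta\times(-1,1))$,
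\[
\langle a(x,D)(1-D^2)u,u\rangle_\beta+\langle a(x,D)h\partial_nu,h\partial_nu\rangle_\beta\longrightarrow\int a\sqrt{1-\xi^2}\,d\mu_\ell .
\]
By Lemma \ref{noncon}, $f$ is microlocally bounded in $L^2$ on $|\xi|<1$. Its semiclassical measure there is thus
\begin{equation}\label{nu}
\nu=(1-\xi^2)^{-1/2}\mu_\ell\quad(u\text{ even}),\qquad \nu=(1-\xi^2)^{1/2}\mu_\ell\quad(u\text{ odd}).
\end{equation}
Since $f$ is real, $\nu$ is invariant under $\xi\mapsto-\xi$.

If $w$ is a compactly supported complex measure on $\mathbb R$ and $p(\xi)=\hat w(\xi)=\int e^{-it\xi}dw(t)$, we write $p(D)f(x)=\int f(x-ht)\,dw(t)$.

\begin{lemma}\label{limit}
Suppose that $p$ vanishes to second order at $\pm1$. Then for $\chi\in C_0(\beta)$, meaning continuous with compact support,
\[
\int\chi|p(D)f|^2dx\longrightarrow\int\chi(x)|p(\xi)|^2d\nu,
\]
and the limit is finite. If $E_j\subset\beta$ and $|E_j|=o(\lambda_j^{-1/2})$, then $\int_{E_j}|p(D)f|^2dx\to0$.
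\end{lemma}
\begin{proof}
By the Paley--Wiener theorem, $q=p/(1-\xi^2)$ is the Fourier transform of a compactly supported continuous function, and $p(D)f=q(D)g$. The last assertion follows from Minkowski's inequality and Lemma \ref{noncon} on a slightly longer segment, on letting $j\to\infty$ and then $T\to\infty$.

Let $\omega$ be any semiclassical measure of the bounded sequence $g$. No mass escapes to $\xi=\infty$, since $Dg$ is bounded. By ellipticity $\omega$ vanishes on $|\xi|>1$, and on $|\xi|<1$ it equals $(1-\xi^2)^2\nu$. As $q(\pm1)=0$, we get $\int\chi|q|^2d\omega=\int\chi|p|^2d\nu$.
\end{proof}

\subsection{Domination by the zero frequency}
Fej\'er's inequality \cite{Fej} states that a nonnegative trigonometric polynomial $\sum_{|k|\le l}a_ke^{ik\theta}$ satisfies $|a_1|\le a_0\cos\frac\pi{l+2}$. Put
\[
\kappa_l=\sec^2\frac{\pi}{l+2},\qquad W_\delta(\xi)=\max(1-|\xi|/\delta,0)^2 .
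\]
In particular $\kappa_1=4$ and $\kappa_2=2$.

\begin{lemma}\label{major}
Assume $S_\beta(u_j)=o(\lambda_j^{1/2})$. Let $l\ge1$ and $0<\kappa'<\kappa_l$. Let $0\le\chi\in C_0(\beta)$, and let $\zeta:\operatorname{supp}\chi\to(\frac1{l+1},1)$ be continuous. Then for all small $\delta>0$,
\[
\kappa'\int\chi(x)W_\delta(\xi-\zeta(x))\,d\nu\le\int\chi(x)W_\delta(\xi)\,d\nu .
\]
\end{lemma}
\begin{proof}
It suffices to treat constant $\zeta$ in a compact set $J\subset(\frac1{l+1},1)$, with a threshold for $\delta$ depending only on $J,l,\kappa'$. The general case follows for each such $\delta$ by applying finer and finer partitions of unity to $\chi$.

Fix a large integer $N$. Let $K$ consist of $0,\pm1$ and the integers $k$ with $l<|k|<N$. The numbers $z=\pm1-k\zeta$, $k\in K$, are bounded away from $0$, uniformly for $\zeta\in J$. The product
\[
p(\xi)=\prod_z\cos^2\frac{\pi\xi}{2z}
\]
has a double zero at each $z$, and is the Fourier transform of a finitely supported probability measure $\sigma$. Let $\Phi\ge0$ have Fourier transform $\sqrt{W_\delta}$. For $R>0$ put $w=\sigma*(\mathbf 1_{[-R,R]}\Phi)\ge0$ and
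\[
f_k(x)=\hat w(D-k\zeta)f(x)=\int f(x-ht)e^{ik\zeta t}w(t)\,dt .
\]
Lemma \ref{limit} applies to $f_k$ for each $k\in K$.

For $x\in\operatorname{supp}\chi$ outside a set of length $O(hS_\beta(u))=o(\lambda^{-1/2})$, the function $f$ has one sign on $x-h\operatorname{supp}w$. Say it is nonnegative there. Positivity of the Fej\'er kernel gives $\sum_{|k|<N}(1-|k|/N)f_k(x)e^{ik\theta}\ge0$ for all $\theta$. Replace the terms with $|k|>l$ by $|f_k(x)|$ and apply Fej\'er's inequality:
\[
(1-1/N)\sqrt{\kappa_l}\,|f_1(x)|\le|f_0(x)|+\sum_{l<|k|<N}|f_k(x)| .
\]
Take norms in $L^2(\chi\,dx)$ and let $j\to\infty$. By Lemma \ref{limit} the exceptional set contributes nothing. Then let $R\to\infty$, using $|\hat w|\le|p|$ and dominated convergence. We obtain the same inequality with $|f_k(x)|$ replaced by
\[
\Big(\int\chi(x)\,p(\xi-k\zeta)^2\,W_\delta(\xi-k\zeta)\,d\nu\Big)^{1/2}.
\]
If $\delta<(l+1)\min J-1$, the terms with $|k|>l$ vanish. Finally $p\le1$, and $\min_{[-\delta,\delta]}p\to1$ as $\delta\to0$, uniformly in $\zeta\in J$. The lemma follows if $N$ was chosen with $(1-1/N)^2\kappa_l>\kappa'$.
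\end{proof}

\begin{proof}[Proof of Theorem \ref{que}]
If the theorem fails, there is a subsequence of fixed parity with $S_\beta(u_j)=o(\lambda_j^{1/2})$. By QUE, $\mu_\ell$ is a positive multiple of $dx\,d\xi$. Apply Lemma \ref{major} with $l=1$, $\zeta=3/5$ and $\kappa'=2$, divide by $\delta$, and let $\delta\to0$. By \eqref{nu} we get $2(4/5)^{\mp1}\le1$, which is false.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), lift the forms to $\Gamma(2)\backslash\mathbb H$, with $\tau z=-\bar z$. QUE holds by \cite{Lin,Sou}, and for even forms at least $\frac12S_\beta(u)$ nodal domains meet $\beta$ by \cite[(6)]{GRS1}. For (2), use the quantum ergodicity theorem \cite[Ch.~15]{Zw} and the bound $\mathcal N(u)\ge\frac12S_\beta(u)-O_M(1)$ of \cite[\S6]{JZ}.
\end{proof}

\section{A measure on the mirrors of a triangle group}\label{mirror}
Let $\widetilde\Gamma$ be the group generated by the reflections in the sides of $\Omega$. A \emph{mirror} is the fixed line in $\mathbb H$ of a reflection in $\widetilde\Gamma$. For $0<\xi<1$ put $\kappa(\xi)=\kappa_{\lfloor1/\xi\rfloor}$. Thus $\kappa(\xi)=4$ for $\xi>1/2$, and
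\begin{equation}\label{table}
\frac1{\kappa(\xi)(1-\xi^2)}\le
\begin{cases}
2/3,&1/3<\xi\le1/2,\\
0.737,&1/4<\xi\le1/3,\\
0.8,&1/5<\xi\le1/4,\\
(1-\xi^2)^3,&\xi\le1/5 .
\end{cases}
\end{equation}
The last line holds because $\cos^2\frac\pi{l+2}\le e^{-\pi^2/(l+2)^2}\le e^{-4/(l^2-1)}\le(1-l^{-2})^4$ for $l\ge5$.

\begin{lemma}\label{eta}
Suppose that $\lambda_j\to\infty$ and $S_\beta(u_j)=o(\lambda_j^{1/2})$ for all three sides $\beta$ of $\Omega$. Then there is a nonzero $\widetilde\Gamma$-invariant Radon measure $\eta$ on the disjoint union of the mirrors with the following property. Let $\ell,\ell'$ be mirrors, and let $U$ be the set of $y\in\ell$ at which the perpendicular to $\ell$ meets $\ell'$, at a point $x$, with angle $\varphi\in(0,\pi/2)$. Regard $y$ and $\varphi$ as functions of $x$. Then for every Borel function $G\ge0$ on $\ell$ vanishing outside $U$,
\begin{equation}\label{branch}
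\int_\ell G\,d\eta\le\int_{\ell'}\frac{G(y)}{\kappa(\cos\varphi)\sin\varphi}\,d\eta(x).
\end{equation}
\end{lemma}
\begin{proof}
Choose a torsion-free subgroup $\Gamma_0\subset\Gamma$ of finite index that is normal in $\widetilde\Gamma$. Lift $u_j$ to the closed surface $M=\Gamma_0\backslash\mathbb H$ and renormalize. Pass to a subsequence of fixed parity with a semiclassical measure $\mu$, which is a probability measure. Every reflection descends to an involution of $M$, and a bounded segment of a mirror is covered by finitely many translates of sides of $\Omega$. So \S\ref{few} applies on each mirror $\ell$ and gives a $\widetilde\Gamma$-invariant family of measures $\nu_\ell$. Every geodesic crosses some mirror transversally, so not all $\nu_\ell$ vanish.

Let $\eta^\delta$ be the measure whose restriction to $\ell$ is the projection of $W_\delta(\xi)\nu_\ell$ to $\ell$. It is nonzero for small $\delta$. To see this, take $(x,\zeta)$ in the support of some $\nu_\ell$ with $\zeta\ge0$; the claim is clear if $\zeta=0$, and follows from Lemma \ref{major} otherwise. Normalize $\eta^\delta$ so that the closed sides of $\Omega$ have total mass one, and let $\eta$ be a weak limit along a sequence $\delta\to0$. It is nonzero because the sides are compact.

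Fix $y_0\in U$. Following geodesics from $\ell$ to $\ell'$ defines a map $(y,\xi)\mapsto(x,\xi')$ near $(y_0,0)$, which preserves area and carries $\mu_\ell$ to $\mu_{\ell'}$. With $\ell'$ suitably oriented, it takes $\{\xi=0\}$ to the graph $\xi'=\zeta(x):=\cos\varphi$. Along $\{\xi=0\}$,
\[
|dx/dy|=\cosh \mathrm{dist}(x,y)/\sin\varphi>1 .
\]
Preservation of area therefore gives $|\xi'-\zeta(x)|\le|\xi|$ near $(y_0,0)$, so that $W_\delta(\xi'-\zeta(x))\ge W_\delta(\xi)$.

Suppose $\zeta>1/(l+1)$ at the image of $y_0$, and let $\chi\ge0$ be continuous and supported near that image. For either parity $\nu_{\ell'}\ge\sqrt{1-\xi'^2}\,\mu_{\ell'}$, while $\nu_\ell=(1+O(\xi^2))\mu_\ell$. Hence Lemma \ref{major} on $\ell'$ gives
\[
\kappa'\int_\ell\big(\chi(x(y))\sin\varphi-o(1)\big)\,d\eta^\delta(y)\le\int_{\ell'}\chi\,d\eta^\delta ,
\]
where the error is supported near $y_0$ and tends to zero uniformly as $\delta\to0$. Let $\delta\to0$ and then $\kappa'\to\kappa_l$. We find that, on the open set where $\zeta>1/(l+1)$, the measure $\eta|_{\ell'}$ dominates the image of $\kappa_l\sin\varphi\cdot\eta|_U$ under the injective map $y\mapsto x$. Restrict this to the set where $\lfloor1/\zeta\rfloor=l$ and sum over $l$.
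\end{proof}

\section{Perpendiculars in a hyperbolic triangle}\label{geom}
In this section $\eta$ is a $\widetilde\Gamma$-invariant Radon measure satisfying \eqref{branch}, and $\mathcal T$ is a compact triangle bounded by mirrors, with all angles at most $\pi/3$.

\begin{theorem}\label{vanish}
The measure $\eta$ vanishes on the closed sides of $\mathcal T$.
\end{theorem}

The \emph{first hit} of a point $y$ on a side is the point where the inward perpendicular at $y$ leaves $\mathcal T$. At a vertex of angle $\alpha$ we may apply \eqref{branch} in both directions with $x=y$ and $\varphi=\pi/2-\alpha$. Since $\kappa(\sin\alpha)\cos\alpha>1$, the vertex is not an atom of $\eta$ on either side. By \eqref{branch} again, neither are the feet of the altitudes. We disregard these points.

\subsection{A linear weight}
Let $c_i\in[\frac12,1)$ be the cosine of the angle at vertex $i$, and let $\{i,j,k\}$ denote the three vertices. In the hyperboloid model, let $e_i$ be the inward unit normal of the side opposite $i$, so that $\langle e_i,e_j\rangle=-c_k$. We use the linear coordinates $x_i=\langle x,e_i\rangle$. For $x\in\mathcal T$, $x_i$ is the $\sinh$ of the distance to the side opposite $i$.

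For $x$ on the side $ik$, the vector $P_ix=x-x_ke_k$ has coordinates
\begin{equation}\label{proj}
(P_ix)_i=x_i+c_jx_k,\qquad(P_ix)_j=c_ix_k,\qquad(P_ix)_k=0 .
\end{equation}
It equals $y\cosh t$, where $y$ is the point of the side $ij$ with first hit $x$, and $t=\mathrm{dist}(x,y)$. The right triangle with vertices $i,y,x$ gives $\sin\varphi=c_i/\cosh t$. So if $H$ is linear on each side,
\begin{equation}\label{homog}
H(y)/\sin\varphi=H(P_ix)/c_i .
\end{equation}
For $x$ on the side $ik$ we put
\[
\mathcal LH(x)=\frac{H(P_ix)}{4c_i}+\frac{H(P_kx)}{4c_k}.
\]

\begin{lemma}\label{weight}
There is a function $H$, given on each side $ij$ by a linear form in $x_i,x_j$ with positive coefficients, such that $\mathcal LH<H$.
\end{lemma}
\begin{proof}
The operator $\mathcal L$ acts on the six coefficients by a nonnegative matrix. If its spectral radius is less than one, we may take $H=\sum_{n\ge0}\mathcal L^nH_0$, where $H_0$ has all coefficients equal to $1$.

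Otherwise, the Perron--Frobenius theorem for the transpose and \eqref{proj} give numbers $m_{ij}\ge0$, not all zero, with
\[
m_{ij}\le\frac{m_{ik}+c_jm_{ki}}{4c_i}+\frac{m_{kj}}4 .
\]
Here $m_{ij}$ corresponds to the coordinate $x_i$ on the side $ij$. Put $t_i=1/(4c_i)\in(\frac14,\frac12]$, $n_{ij}=m_{ij}/c_j$ and $n_i=n_{ij}+n_{ik}$. Then $n_{ij}\le(t_it_j/t_k)n_{ik}+n_k/4$. Combining this with the same inequality for $n_{ik}$ gives
\[
4(1-t_i^2)n_i\le(1+t_it_k/t_j)n_k+(1+t_it_j/t_k)n_j .
\]
For the index $i$ maximizing $(1-t_i^2)n_i$, it follows that
\[
4\le\frac{1+t_it_k/t_j}{1-t_k^2}+\frac{1+t_it_j/t_k}{1-t_j^2}.
\]
The right side is strictly increasing in $t_i$ and strictly convex in each of $t_j,t_k$. For $t_i=\frac12$, its values at the corners of $[\frac14,\frac12]^2$ are $4,4,4,\frac{16}5$. Since $t_j,t_k>\frac14$, we must have $t_i=t_j=t_k=\frac12$. All three angles then equal $\pi/3$, which is impossible in $\mathbb H$.
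\end{proof}

If every first hit had $\cos\varphi>1/2$, then \eqref{branch} and \eqref{homog} would give $\int H\,d\eta\le\int\mathcal LH\,d\eta$, and Theorem \ref{vanish} would follow. This condition fails near vertices of angle less than $\pi/6$. We compensate by continuing the perpendiculars that arrive there to the next mirror.

\subsection{Small angles}
Name the vertices $A,B,C$. Let $\gamma$ be the angle at $C$ and $c=\cos\gamma$. For a point of $CA\cup CB$ at distance $d>0$ from $C$ put
\[
\xi=\sin\gamma\cosh d,\qquad a=\sin\gamma\sinh d,\qquad b=\xi+a .
\]
If its first hit lies on the other side through $C$, the angle there satisfies $\cos\varphi=\xi$. Call the point \emph{deep for $C$} if $\xi\le1/2$. Suppose such points exist, so that $c>\sqrt3/2$, and put $r=\sqrt{4c^2-3}\le2c-1$. A point is deep for $C$ exactly when $\tanh d=a/\xi\le r$, and then $b\le(1+r)/2\le c$.

Let $x\in CA$ be deep for $C$. Its coordinates are $x_A=a$, $x_B=0$ and $x_C=:v$. We claim that
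\begin{equation}\label{height}
v/c_A\ge(c+\tfrac12)/b .
\end{equation}
Put $V=\sqrt{v^2+1-c_A^2}$ and $e=c_B+cc_A$. Expanding $\langle e_A,e_C\rangle$ in the frame formed by $x$, $e_B$ and the unit tangent of $CA$ gives $e=av+\xi V$. Hence $V+v\ge e/\xi$. Since $2e\ge1+c_A$,
\[
bv=e-\frac{\xi(1-c_A^2)}{V+v}\ge e-\frac{1-c_A^2}{4e}\ge e-\frac{1-c_A}2\ge(c+\tfrac12)c_A ,
\]
which proves \eqref{height}. In particular $v/a>c_A/c$. Thus $x$ lies between $C$ and the foot of the altitude from $B$, and its first hit is on $CB$. The same statements hold with $A$ and $B$ exchanged.

If $y$ is deep for $C$ with first hit $x$, and $s=\sqrt{1-\xi(y)^2}$, then the right triangle $Cyx$ gives
\begin{equation}\label{step}
a(x)=a(y)/s,\qquad\xi(x)=c\,\xi(y)/s,\qquad\xi(y)^{-2}=1+c^2\xi(x)^{-2}.
\end{equation}
For $m\geq0$ let $Z_m$ be the set of points of $CA\cup CB$ with $c^{m+1}r<\tanh d\le c^mr$. These sets partition the points deep for $C$. The first hit maps $Z_m$ into $Z_{m-1}$, and maps $Z_0$ to points that are not deep for $C$. By \eqref{step},
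\begin{equation}\label{level}
\xi^{-2}<m+5\quad\text{on }Z_m .
\end{equation}

\begin{lemma}\label{tail}
We have $\displaystyle\sum_{m\ge4}\int_{Z_m}\frac{d\eta}b\le\frac58\int_{Z_0}\frac{d\eta}b$.
\end{lemma}
\begin{proof}
By \eqref{branch} and \eqref{step}, $\int_{Z_m}d\eta/b\le\theta_m\int_{Z_{m-1}}d\eta/b$ for $m\ge1$, where
\[
\theta_m=\sup_{Z_m}\frac{c\xi+a}{\xi+a}\cdot\frac1{\kappa(\xi)(1-\xi^2)} .
\]
The first factor is at most $(1+c)/2$. For $m\le4$ we have $\kappa(\xi)=2$ by \eqref{level}. Also $(1-\xi^2)^{-1}\le1+1/(4c^2)$, because the first hit is deep. So $\theta_m\le\frac14(1+c)(1+\frac1{4c^2})\le\frac58$, by convexity on $[\sqrt3/2,1]$.

By \eqref{table} and \eqref{level}, $\theta_m\le0.737$ for $m\le11$, $\theta_m\le0.8$ for $m\le20$, and $\theta_m\le(\frac{m+4}{m+5})^3$ for $m\ge21$. As $\sum_{n\ge26}(25/n)^3\le12.5$,
\begin{align*}
\sum_{m\ge4}\theta_1\cdots\theta_m&\le\Big(\frac58\Big)^4\Big(\sum_{i=0}^70.737^i+0.737^7\Big(\sum_{i=1}^90.8^i+12.5\cdot0.8^9\Big)\Big)\\
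&\le0.1526\,(3.472+0.608)<\frac58 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{second}
Let $Y$ be the set of points of $AB$ whose first hit is deep for $C$. Then these hits have $\cos\varphi>1/2$, and the function $H$ of Lemma \ref{weight} satisfies
\[
\int_YH\,d\eta\le\frac12\int_{Z_0}H\,d\eta .
\]
\end{lemma}
\begin{proof}
Let $y\in Y$ have first hit $x$, say on $CA$, with angle $\varphi$. The letters $d,\xi,a,b,v$ refer to $x$. From $\sin\varphi=c_A/\sqrt{1+v^2}$ and \eqref{height},
\begin{equation}\label{cot}
\cot\varphi\ge\frac{c+\frac12}b\ge\frac{3c}{1+r}>\frac{4c}{r^2+2}=\frac{4c}{4c^2-1}>1 .
\end{equation}
This gives the first assertion.

Continue the perpendicular across $CA$. By \eqref{cot} and $\xi\leq1/2$, the number $c\cos\varphi-\xi\sin\varphi$ lies in $(\frac12,1)$. By the law of cosines for angles, the perpendicular therefore meets the mirror image of the ray $CB$ in $CA$, at a point $x'$. The triangle $Cxx'$ has angles $\gamma,\varphi,\pi-\varphi'$, where
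\[
\cos\varphi'=c\cos\varphi-\xi\sin\varphi>\tfrac12 .
\]
So $\kappa(\cos\varphi')=4$. Let $d',\xi',a',b'$ refer to $x'$. We need two further facts.

\emph{First, $\tanh d'\le c^4r$.} The cotangent formula in $Cxx'$, \eqref{cot} and $\sin^2\gamma=b(\xi-a)$ give
\[
\frac{\tanh d}{\tanh d'}=c+\frac{\sin^2\gamma\cot\varphi}\xi\ge c+(c+\tfrac12)(1-r).
\]
With $\sigma=\sin^2\gamma<\frac14$ we have $c\ge1-0.6\sigma$, $c+\frac12\ge1.36$, and
\[
1-r=1-\sqrt{1-4\sigma}=2\sigma+2\sigma^2+4\sigma^3+10\sigma^4+\cdots .
\]
Since $2.12\sigma+2.72\sigma^2\ge2\sigma+3\sigma^2$, comparison of the remaining coefficients shows that the ratio is at least $\sum_{n\geq0}(n+1)\sigma^n=c^{-4}$.

\emph{Second, $\sin\varphi'\ge b'$.} Write $s=\sin\varphi$ and $k=\cos\varphi$, so that $s<k$. The laws of sines and cosines give $a'\sin\varphi'=as$ and $\xi'\sin\varphi'=k-c\cos\varphi'=\sigma k+c\xi s$. Therefore
\[
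\sin\varphi'\,(\sin\varphi'-b')=(c\xi-a)s+s^2\Big(1-\xi^2-\frac{2c\xi s+\sigma k}{1+k}\Big).
\]
This is nonnegative, since $a\le r\xi\le c\xi$, $1-\xi^2\ge\frac34$, and the fraction is at most $\frac58$.

Let $F$ be the vector with $(F_A,F_B,F_C)=(c_B,c_A,0)$. By \eqref{proj},
\[
(y_A,y_B)=(a+c_Bv,\ c_Av)/\sqrt{1+v^2}.
\]
As $a/c_B\le r$, the Cauchy--Schwarz inequality gives $H(y)\le\sqrt{1+r^2}\,H(F)\le\sqrt2\,c\,H(F)$.

Apply \eqref{branch} to $y\mapsto x'$, and reflect $x'$ back onto $CB$ using the invariance of $\eta$. The reflected point lies in $\bigcup_{m\ge4}Z_m$. The points of $Y$ with first hit on $CB$ are sent in the same way to $CA$. With Lemma \ref{tail} we obtain
\begin{equation}\label{upper}
\int_YH\,d\eta\le\frac{\sqrt2\,c}4H(F)\sum_{m\ge4}\int_{Z_m}\frac{d\eta}b\le\frac{5\sqrt2}{32}\,c\,H(F)\int_{Z_0}\frac{d\eta}b .
\end{equation}

It remains to bound $H$ from below on $Z_0$. For $z$ on $CA$, \eqref{proj} gives $H(P_Az)\ge z_CH(F)$ and $(P_Cz)_C\ge z_C$. Thus $H\geq\mathcal LH$ implies
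\[
H(z)\ge\frac{z_CH(F)}{4c_A}+\frac14H(P_Cz),
\]
and likewise on $CB$ with $c_B$ in place of $c_A$. Iterate this, and use $c_A/c_B\ge\frac12$ and \eqref{height}. For $z\in Z_0\cap CA$ we get
\[
H(z)\ge\frac{z_CH(F)}{4c_A}\Big(1+\frac18\Big)\frac{16}{15}\ge\frac3{10}\Big(c+\frac12\Big)\frac{H(F)}{b(z)}\ge\frac9{20}\,c\,\frac{H(F)}{b(z)} .
\]
The final bound holds on $Z_0\cap CB$ by symmetry. Since $5\sqrt2/32<9/40$, the lemma follows from \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Let $X$ be the set of points of $\partial\mathcal T$ that are not deep for any vertex. Let $Y^*$ and $Z^*$ be the unions of the sets $Y$ and $Z_0$ over the three vertices. These unions are disjoint, and by the first assertion of Lemma \ref{second}, $Y^*\subset X$.

Points of $X\setminus Y^*$ have first hit in $X$ with $\kappa(\cos\varphi)=4$. Points of $Z^*$ have first hit in $X$ with $\kappa(\cos\varphi)=2$, by \eqref{level}. So Lemma \ref{second}, \eqref{branch} and \eqref{homog} give
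\[
\int_XH\,d\eta\le\int_{X\setminus Y^*}H\,d\eta+\frac12\int_{Z^*}H\,d\eta\le\int_X\mathcal LH\,d\eta .
\]
As $\mathcal LH<H$, we conclude that $\eta(X)=0$. Then \eqref{branch} gives $\eta(Z_m)=0$ at each vertex, by induction on $m$.
\end{proof}

\section{Proof of Theorem \ref{main}}
Suppose that the assertion on sign changes fails. Then Lemma \ref{eta} provides a nonzero measure $\eta$. We show that $\eta$ vanishes on the sides of $\Omega$, which contradicts its invariance. If $\Omega$ has no right angle, this is Theorem \ref{vanish}. Otherwise let its angles be $\pi/2,\pi/p,\pi/q$, with $3\le p\le q$.

If $q\ge6$, double $\Omega$ across the leg that ends at the angle $\pi/q$. The resulting triangle is bounded by mirrors and has angles $\pi/p,\pi/p,2\pi/q$. By Theorem \ref{vanish}, $\eta$ vanishes on the hypotenuse of $\Omega$. Every perpendicular from a leg meets the hypotenuse at an acute angle, so by \eqref{branch} $\eta$ vanishes on the legs as well.

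There remain $(p,q)=(4,5)$ and $(5,5)$. Let $\alpha,\alpha'$ be the two acute angles, in either order. The perpendiculars from the leg at $\alpha$ meet the hypotenuse with $\alpha'\le\varphi\le\pi/2-\alpha$. Those from the hypotenuse that meet this leg have $\varphi\le\pi/2-\alpha$ and $\cot\varphi\le\cos\alpha'/\cos\alpha<\sqrt3$. In all cases $\pi/6<\varphi<\pi/3$, so $\kappa(\cos\varphi)\sin\varphi>2$. By \eqref{branch}, each leg has at most half the mass of the hypotenuse, and the hypotenuse has at most half the mass of the two legs together. All three masses are therefore zero.

Thus for large $\lambda$ some side of $\Omega$ carries $S\gg\lambda^{1/2}$ sign changes. We finish with the planar case of the topological argument of \cite{GRS1,JZ}. Choose $S+1$ points, in order along the interior of that side, at which $f$ has alternating signs. Near each of them $u$ has one sign in the interior of $\Omega$. We obtain a sequence $U_0,\dots,U_S$ of nodal domains in the interior of $\Omega$, with $U_i\ne U_{i+1}$.

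By the Jordan curve theorem this sequence has no subsequence $U,U',U,U'$ with $U\ne U'$. A sequence in $k$ letters with these two properties has length at most $2k-1$, as one sees by splitting it at the occurrences of its first letter and using induction. Distinct nodal domains in the interior of $\Omega$ lie in distinct nodal domains of $\Gamma\backslash\mathbb H$, since $u$ is even or odd. Hence
\[
\mathcal N(u)\ge S/2+1\gg\lambda^{1/2}.
\]
For bounded $\lambda$ the estimate follows from $\mathcal N(u)\ge1$. \qed

\end{document}
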